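\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\numberwithin{equation}{section}

\title{Common zeros of smooth commuting vector fields in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that smooth commuting vector fields on a three-dimensional manifold have a common zero in every relatively compact open set in which one of them has non-zero Poincar\'e--Hopf index. This answers, for smooth fields in dimension three, a question raised by Bonatti in 1992. Previous results require analyticity \cite{Bon}, or additional hypotheses on the collinearity set or on the dynamics \cite{BS,ABS}. We also comment on the $C^1$ case, which remains open.
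\end{abstract}

\noindent Keywords: commuting vector fields, common zeros, Poincar\'e--Hopf index, Kopell's lemma.

\smallskip
\noindent MSC2020: 37C25, 37C85, 57R25, 57S20.

\section{Introduction}

This paper is concerned with the extension to dimension three of a theorem of Lima \cite{Lima}: commuting vector fields on a closed surface with non-zero Euler characteristic have a common zero. Since closed three-manifolds have zero Euler characteristic, the meaningful version of the problem is local. Let $U$ be a relatively compact open subset of a manifold $M$, let $X$ be a vector field without zeros on $\partial U$, and let $\Ind(X,U)$ be its Poincar\'e--Hopf index in $U$. Bonatti \cite{Bon} asked whether
\begin{equation}\label{eq:question}
[X,Y]=0\quad\text{and}\quad \Ind(X,U)\neq0\qquad\Longrightarrow\qquad X(p)=Y(p)=0\ \text{ for some }p\in U.
\end{equation}
An isolated zero of $X$ is automatically a zero of $Y$. The difficulty is that the zero set of $X$ may be a complicated compact set on which $Y$ flows without stopping. In dimension three, \eqref{eq:question} is stated in \cite{ABS} as a conjecture for $C^1$ fields. The results known to us are the following.

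\begin{theorem}[\cite{Bon,BS,ABS}]
If $\dim M=3$, the implication \eqref{eq:question} holds in each of these cases:
\begin{enumerate}
\item $X,Y$ are real analytic;
\item $X,Y$ are $C^1$, and the set where they are collinear is contained in a $C^1$ surface;
\item $X,Y$ are $C^3$, and either every periodic orbit of $Y$ along which they are collinear is partially hyperbolic, or the flow of $Y$ preserves a transverse plane field.
\end{enumerate}
\end{theorem}

The first case is due to Bonatti and also holds in dimension four. The second is due to Bonatti and Santiago, and the third to Alvarez, Bonatti and Santiago. For $C^\infty$ fields these results leave open the situation in which the collinearity set is wild and contains periodic orbits with no hyperbolicity. Here we prove \eqref{eq:question} for $C^\infty$ fields in dimension three with no further assumption, and for any number of commuting fields.

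\medskip

Our starting point is the way in which Rebucci and Zizza \cite{RZ} exploit a vanishing Lie bracket for rough planar fields. They observe that $X\wedge Y$ is transported linearly by the flows, so that the plane splits into the invariant regions $\{X\wedge Y\ne0\}$ and $\{X\wedge Y=0\}$. In the second region, the ratio of the two fields is constant along trajectories. For smooth fields these facts are classical. We use them to compare the two regions quantitatively. If $Y\ne0$, the ratio extends to a function $\mu$ defined also where the fields are independent, and
\begin{equation}\label{eq:idea}
|Y(\mu)|\le C\,|X\wedge Y| .
\end{equation}
A non-zero index forces the component of $X$ transverse to $Y$ to oscillate rapidly near some closed orbit, and hence to be very small. By \eqref{eq:idea}, the flow of $Y$ then almost preserves the level surfaces of $\mu$. On a surface, however, such oscillations are forbidden by Kopell's lemma \cite{Kop}.

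\subsubsection*{The planar problem}
In Section \ref{S:planar} we make the last step rigorous. On a disc transverse to a closed orbit of $Y$, the field $X$ induces a planar field $V$ which is invariant under the return map $P$. We use $y=\mu$ as one of the coordinates. Then \eqref{eq:idea} says that the vertical displacement of $P$ is controlled by $V$. Proposition \ref{prop:kopell} is a version of Kopell's lemma for this situation: if both components of $V$ vanish somewhere in each horizontal fundamental segment of $P$, then $V$ vanishes on a whole segment issuing from the fixed point.

Two points are new. First, we use no invariant manifold and no hyperbolicity. We estimate $V$ and $DV$ together, going backwards from the places where $P$ moves most slowly. Second, we need no regularity of the set of fixed points of $P$. We touch this set with a cone and work at the point of contact.

\subsubsection*{The three-dimensional problem}
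In Section \ref{S:three} we first replace $X$ by a generic nearby linear combination $W$ of the given fields. If there are no common zeros, the zero set of $W$ lies in a surface, and the index is a sum of winding numbers. The use of Sard's theorem and of the dynamics of flows on surfaces at this stage, and the computation of the index through winding numbers along closed orbits, follow \cite{BS,ABS}.

We then apply the planar result twice. It shows that the frontier of the zero set consists of closed orbits, and that the winding number next to each of them is zero. This gives our main result.

\begin{theorem}\label{thm:main}
Let $M$ be a three-dimensional manifold and let $\mathcal F$ be a family of pairwise commuting $C^\infty$ vector fields on $M$. Let $X\in\mathcal F$ and let $U\subset M$ be a relatively compact open set such that $X$ has no zeros on $\partial U$. If $\Ind(X,U)\neq0$, then there is a point of $U$ at which all the fields of $\mathcal F$ vanish.
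\end{theorem}

The manifold need not be orientable and the fields need not be complete. By the Poincar\'e--Hopf theorem, a field pointing inwards along the boundary of a compact three-dimensional domain $N$ has index $-\chi(N)$ in it. Hence we obtain the following.

\begin{corollary}
Let $N\subset M$ be a compact three-dimensional domain with smooth boundary and $\chi(N)\ne0$, for instance a ball. If one member of a family of commuting $C^\infty$ vector fields points strictly inwards along $\partial N$, then the family has a common zero in $N$.
\end{corollary}

\subsubsection*{Outline of the paper}
Section \ref{S:prelim} recalls what we need about the index, flows on surfaces and commuting fields. Section \ref{S:planar} contains the planar result, and Section \ref{S:three} the proof of Theorem \ref{thm:main}. In Section \ref{S:remarks} we indicate where smoothness is used and what is left open.

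\section{Preliminaries}\label{S:prelim}
From now on all objects are $C^\infty$. We write $Z(X)$ for the zero set of $X$. At a point $p\in Z(X)$, the derivative $DX(p)$ is a well-defined endomorphism of $T_pM$.

\subsection{The Poincar\'e--Hopf index}
The integer $\Ind(X,U)$ is the sum of the local indices of the zeros in $U$ of any sufficiently close field with isolated zeros. We use the following standard properties.
\begin{itemize}
\item[(I1)] The index does not change under deformations of $X$ without zeros on $\partial U$, nor if $U$ is replaced by a smaller open neighbourhood of $Z(X)\cap U$.
\item[(I2)] Lifting to a $k$-sheeted covering multiplies the index by $k$.
\item[(I3)] Let $(e_0,e_1,e_2)$ be a frame on $U$ and $X=f_0e_0+f_1e_1+f_2e_2$. Assume that $0$ is a regular value of $f_0$. Let $F\subset\{f_0=0\}$ be a compact surface containing $Z(X)\cap U$ in its relative interior. If $(f_1,f_2)$ has winding number zero along every component of $\partial F$, then $\Ind(X,U)=0$.
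\end{itemize}
Indeed, in (I3) the index is the degree of $(f_0,f_1,f_2)$ at the origin. With suitable orientations this equals the degree of $(f_1,f_2)$ on $F$, which is the total winding number along $\partial F$.

\subsection{Flows on surfaces}
\begin{theorem}[Schwartz \cite{Sch}]\label{thm:schwartz}
A minimal set of a $C^2$ flow on a closed connected surface is a fixed point, a closed orbit, or the whole surface.
\end{theorem}

Let $S$ be an orientable surface with a nowhere vanishing vector field. Near a closed orbit $\gamma$, take a transverse arc with a coordinate $x$ vanishing on $\gamma$. The return map $r$ is increasing. We say that an orbit \emph{spirals to $\gamma$} if, for one choice of the sign of $x$, it meets the arc at points $\xi_0>\xi_1>\dots\to0$ which are successive iterates of $r$ or of $r^{-1}$.

\begin{lemma}\label{lem:surface}
Let $K\subset S$ be compact and invariant. Every non-closed orbit in $K$ either lies in a component of $S$ contained in $K$, or spirals to a closed orbit in $K$.
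\end{lemma}
\begin{proof}
The $\omega$-limit set of the orbit contains a minimal set. Take the double of a compact subsurface containing $K$ in its interior, and cut off the field away from $K$. By Theorem \ref{thm:schwartz}, the minimal set is a component of $S$ or a closed orbit $\gamma$.

In the second case the orbit meets the transverse arc at points accumulating at $0$, say from the right. Fixed points of $r$ cannot accumulate at $0$ from the right, because the orbit would then be trapped between two closed orbits parallel to $\gamma$. Hence the iterates of small positive points under $r$ or under $r^{-1}$ decrease to $0$.
\end{proof}

\subsection{Commuting vector fields}
Let $[W,Y]=0$ and let $\Phi_s$ be the local flow of $Y$. Then $\Phi_s$ preserves $W$ and $Y$. In particular it preserves $Z(W)$, and $DW(p)Y(p)=0$ for $p\in Z(W)$. The next lemma is the form in which we use the splitting of \cite{RZ}.

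\begin{lemma}\label{lem:drift}
Let $\alpha$ be a one-form with $\alpha(Y)\ne0$, and set $\mu=\alpha(W)/\alpha(Y)$. The class of $W$ in $TM/\R Y$ is invariant under $D\Phi_s$. Moreover, there is a one-form $\beta$ such that
\begin{equation}\label{eq:drift}
Y(\mu)=\beta(W),\qquad \beta(Y)=0 .
\end{equation}
\end{lemma}
\begin{proof}
The first statement is immediate. Let $\tilde\alpha=\alpha/\alpha(Y)$ and let $\beta=\mathcal L_Y\tilde\alpha$ be its Lie derivative. Then $Y(\mu)=\beta(W)+\tilde\alpha([Y,W])=\beta(W)$, and $\beta(Y)=Y(\tilde\alpha(Y))=0$.
\end{proof}

\section{Invariant vector fields in the plane}\label{S:planar}
In this section $P$ is a local diffeomorphism of $\R^2$ fixing the origin, and $V=(u,v)$ is a vector field defined near the origin. We write
\[
P(x,y)=\big(x+a(x,y),\,y+b(x,y)\big),\qquad h_y(x)=x+a(x,y),
\]
and we assume:
\begin{itemize}
\item[(H1)] $V\circ P=DP\,V$;
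\item[(H2)] $b=\omega(V)$ for some smooth one-form $\omega$;
\item[(H3)] $V(0)=0$, $DV(0)=0$ and $h_0'(0)>0$.
\end{itemize}
We always work in a small neighbourhood of the origin, in which $h_y'$ is bounded below by a positive constant. By (H2),
\begin{equation}\label{eq:b}
|b|\le C|V|,\qquad |Db|\le C(|V|+|DV|).
\end{equation}
For $z=(x,y)$ we set $z'=(h_y(x),y)$, and we denote by $\sigma(z)$ the closed horizontal segment joining $z'$ and $z$.

\begin{lemma}\label{lem:compare}
Near the origin, $C^{-1}|V(z)|\le|V(z')|\le C|V(z)|$. In particular, the zero set of $V(\cdot,y)$ is invariant under $h_y$ and $h_y^{-1}$.
\end{lemma}
\begin{proof}
We have $|z'-P(z)|=|b(z)|\le C|V(z)|$ and $DV(0)=0$. Hence (H1) gives $V(z')=DP(z)V(z)+o(1)|V(z)|$ as $z\to0$, and $DP(0)$ is invertible.
\end{proof}

Let $\bar x\in(0,1)$ be small, and suppose that
\begin{equation}\label{eq:contract}
a(x,0)<0\qquad\text{for }0<x\le\bar x .
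\end{equation}
Let $\eta>0$ be so small that $a(\bar x,y)<0$ for $|y|\le\eta$. We define
\begin{gather*}
\zeta(y)=\max\{x\in[0,\bar x]:a(x,y)=0\},\\
R_\eta=\{(x,y):|y|\le\eta,\ \max(\zeta(y),0)<x\le\bar x\},
\end{gather*}
with $\max\emptyset=-\infty$. The function $\zeta$ is upper semicontinuous and $\zeta(0)=0$. The set $R_\eta$ is connected, and $a<0$ on it. On each horizontal line, the iterates of $h_y$ decrease until they leave $R_\eta$, or else converge to $\zeta(y)$.

\begin{definition}
We say that $V$ \emph{oscillates} if, for some $\eta>0$ and every $z\in R_\eta$, each of the functions $u,v$ has a zero on $\sigma(z)$.
\end{definition}

\begin{proposition}\label{prop:kopell}
Assume (H1)--(H3) and \eqref{eq:contract}. If $V$ oscillates, then $V(x,0)=0$ for all $x\in(0,\bar x]$.
\end{proposition}

\begin{proof}
\textbf{Step 1: choice of a level.} Fix $0<\kappa<\eta/2$. Let $y_*$ be a maximum point of $\zeta(y)-|y|/\kappa$ on $[-\eta,\eta]$, and put $x_*=\zeta(y_*)$. The maximum is at least $\zeta(0)=0$. Hence
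\[
0\le x_*<\bar x,\qquad a(x_*,y_*)=0,\qquad |y_*|\le\kappa\bar x .
\]
Moreover $\zeta(y)\le x_*+|y-y_*|/\kappa$ for $|y|\le\eta$, so that
\begin{equation}\label{eq:cone}
x_*<x\le\bar x,\quad |y|\le \eta,\quad |y-y_*|<\kappa(x-x_*)\qquad\Longrightarrow\qquad(x,y)\in R_\eta .
\end{equation}
We will prove that
\begin{equation}\label{eq:goal}
V(x,y_*)=0\qquad\text{for }x_*<x\le\bar x .
\end{equation}
This is enough. Indeed, as $\kappa\to0$ we have $y_*\to0$, and $x_*\to0$ by upper semicontinuity, so the proposition follows from the continuity of $V$. From now on $\kappa$ is fixed, and constants may depend on it.

\medskip\noindent
\textbf{Step 2: $V$ is flat where $P$ is slow.} We claim that, for every integer $N\ge2$ and all $x>x_*$ close enough to $x_*$,
\begin{equation}\label{eq:flat}
|V(x,y_*)|+|DV(x,y_*)|\le C_N\,|a(x,y_*)|^N .
\end{equation}
Put $\delta=|a(x,y_*)|$, so that $0<\delta\le C(x-x_*)$, and let $|y-y_*|\le\delta^2$. If $x$ is close to $x_*$, then $(x,y)\in R_\eta$ by \eqref{eq:cone}, and $|a(x,y)|\le C\delta$.

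Consider the points $x^{(i)}=h_y^{-i}(x)$ for $0\le i\le4N$. They are strictly increasing. Since $h_y'$ is bounded below, they lie in $[x,x+C_N\delta]\subset[x,\bar x]$, and so $(x^{(i)},y)\in R_\eta$. The $2N$ intervals $[x^{(i)},x^{(i+1)}]$ with $i<4N$ even are disjoint. Each contains a zero of $u(\cdot,y)$ and a zero of $v(\cdot,y)$, because $V$ oscillates. By Rolle's theorem,
\[
|V(x,y)|\le C_N\delta^{2N},\qquad|\partial_xV(x,y)|\le C_N\delta^{2N-1}.
\]
Using the first bound for $y=y_*$ and $y=y_*+\delta^N$, Taylor's formula gives
\[
|\partial_yV(x,y_*)|\le\delta^{-N}|V(x,y_*+\delta^N)-V(x,y_*)|+C\delta^N\le C_N\delta^N .
\]
This proves \eqref{eq:flat}.

\medskip\noindent
\textbf{Step 3: equations along a horizontal orbit.} Write $h=h_{y_*}$ and fix $x_0\in(x_*,\bar x]$. The points $x_j=h^j(x_0)$ decrease to $x_*$. We set $z_j=(x_j,y_*)$ and
\[
\delta_j=x_j-x_{j+1},\qquad V_j=V(z_j),\qquad B_j=DV(z_j),\qquad
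L_j=\begin{pmatrix}h'(x_j)&\partial_ya(z_j)\\0&1\end{pmatrix}.
\]
By \eqref{eq:b},
\[
|P(z_j)-z_{j+1}|\le C|V_j|,\qquad |DP(z_j)-L_j|\le C(|V_j|+|B_j|).
\]
We evaluate (H1) and its derivative at $z_j$, and then replace $P(z_j)$ by $z_{j+1}$ using Taylor's formula. This gives
\begin{align*}
V_{j+1}&=DP(z_j)V_j+O\big(|V_j|(|V_j|+|B_{j+1}|)\big),\\
B_{j+1}DP(z_j)&=DP(z_j)B_j+O(|V_j|).
\end{align*}
By Lemma \ref{lem:compare} we have $|V_j|\le C|V_{j+1}|$, and the second identity yields $|B_j|\le C(|B_{j+1}|+|V_{j+1}|)$. Replacing $DP(z_j)$ by $L_j$, we obtain
\begin{equation}\label{eq:rec}
\begin{aligned}
V_j&=L_j^{-1}V_{j+1}+r_j,& |r_j|&\le C|V_{j+1}|\big(|V_{j+1}|+|B_{j+1}|\big),\\
B_j&=L_j^{-1}B_{j+1}L_j+s_j,& |s_j|&\le C\big(|V_{j+1}|+|B_{j+1}|^2\big).
\end{aligned}
\end{equation}

\medskip\noindent
\textbf{Step 4: bounds on the linear part.} Since $\delta_j>0$ and $\sum_j\delta_j\le1$, there are infinitely many $n$ such that
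\[
\delta:=\delta_n=\min_{0\le j\le n}\delta_j .
\]
Fix such an $n$. Then $n\le1/\delta$. The constants below do not depend on $n$.

By the mean value theorem, $\delta_{j+1}/\delta_j$ is a value of $h'$ on $[x_{j+1},x_j]$. Hence $h'(x_j)=e^{O(\delta_j)}\delta_{j+1}/\delta_j$. Multiplying these identities, we find for $0\le j\le l\le n$
\[
C^{-1}\delta\le C^{-1}\frac{\delta_l}{\delta_j}\le\prod_{i=j}^{l-1}h'(x_i)\le C\frac{\delta_l}{\delta_j}\le C\delta^{-1}.
\]
Let $\Lambda_{j,l}=L_{l-1}\cdots L_j$, with $\Lambda_{j,j}=\mathrm{Id}$. The off-diagonal entry of $\Lambda_{j,l}$, and that of its inverse, is a sum of at most $n$ terms. Each term is a bounded factor times one of the products above or its reciprocal. Therefore
\begin{equation}\label{eq:Lambda}
|\Lambda_{j,l}|+|\Lambda_{j,l}^{-1}|\le C\delta^{-2}\qquad\text{for }0\le j\le l\le n .
\end{equation}

\medskip\noindent
\textbf{Step 5: backward induction.} Take $n$ as in Step 4 and large, so that $\delta$ is small and $x_n$ is close to $x_*$. By \eqref{eq:flat}, $|V_n|+|B_n|\le C\delta^{15}$. We claim that
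\begin{equation}\label{eq:induction}
|V_j|\le\delta^{12},\qquad|B_j|\le\delta^6\qquad\text{for }0\le j\le n .
\end{equation}
This holds for $j=n$. Suppose that it holds for the indices $j+1,\dots,n$. Then $|r_i|\le C\delta^{18}$ and $|s_i|\le C\delta^{12}$ for $j\le i<n$. Iterating \eqref{eq:rec},
\[
V_j=\Lambda_{j,n}^{-1}V_n+\sum_{i=j}^{n-1}\Lambda_{j,i}^{-1}r_i,\qquad
B_j=\Lambda_{j,n}^{-1}B_n\Lambda_{j,n}+\sum_{i=j}^{n-1}\Lambda_{j,i}^{-1}s_i\Lambda_{j,i}.
\]
By \eqref{eq:Lambda} and $n\le1/\delta$,
\[
|V_j|\le C\delta^{-2}(\delta^{15}+\delta^{17})\le\delta^{12},\qquad
|B_j|\le C\delta^{-4}(\delta^{15}+\delta^{11})\le\delta^6 ,
\]
provided that $\delta$ is small. This proves \eqref{eq:induction}.

In particular $|V(x_0,y_*)|\le\delta_n^{12}$ for infinitely many $n$, so $V(x_0,y_*)=0$. Since $x_0\in(x_*,\bar x]$ was arbitrary, \eqref{eq:goal} follows.
\end{proof}

\section{Commuting vector fields in dimension three}\label{S:three}
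Let $\g$ be a finite-dimensional vector space of pairwise commuting vector fields on a three-manifold $M$. We write $\g(p)=\{Y(p):Y\in\g\}$. Throughout this section, until the final proof, we assume that
\begin{equation}\label{eq:nozero}
\g(p)\ne\{0\}\qquad\text{for every }p\in M.
\end{equation}
Our goal is to show that every element of $\g$ has index zero in every relatively compact open set on whose boundary it does not vanish.

\subsection{Choice of a generic field}
\begin{lemma}\label{lem:generic}
There is a dense set of $W\in\g$ such that, for every $p\in Z(W)$:
\begin{itemize}
\item[(G1)] $\dim\g(p)=1$;
\item[(G2)] $\g(p)$ is contained in the image of $DW(p)$;
\item[(G3)] for every neighbourhood of $p$, all the elements of $\g$ close enough to $W$ have a zero in it.
\end{itemize}
\end{lemma}
\begin{proof}
We show that each condition fails only on a meagre subset of $\g$. Note that a $\sigma$-compact null set is meagre.

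(G1). The open set $\{\dim\g(p)\ge2\}$ is covered by countably many compact boxes with coordinates $(t_1,t_2,s)$ such that $\partial_{t_1},\partial_{t_2}$ are restrictions of elements of $\g$. In such a box, the components $W_1,W_2,W_3$ of any $W\in\g$ depend only on $s$. If $W-c_1\partial_{t_1}-c_2\partial_{t_2}$ has a zero in the box, then $(c_1,c_2)$ lies on the smooth curve $s\mapsto(W_1(s),W_2(s))$, which is a null set. By Fubini's theorem, the closed set of all $W\in\g$ having a zero in the box is null.

(G2). By \eqref{eq:nozero}, $M$ is covered by countably many compact boxes with coordinates $(t,z)\in\R\times\R^2$ such that $\partial_t$ is the restriction of some $Y\in\g$. In such a box, $W=m(z)\partial_t+V(z)$. The field $W-cY$ has a zero at which $Y$ is not in the image of its derivative if and only if, for some $z$,
\[
V(z)=0,\qquad m(z)=c,\qquad dm(z)=0\ \text{ on }\ker DV(z).
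\]
We distinguish three cases.
\begin{itemize}
\item If $\rank DV(z)=2$, then $z$ is an isolated zero of $V$. There are countably many such points.
\item If $\rank DV(z)=1$, the zeros of $V$ near $z$ lie on a smooth curve, namely the zero set of a component of $V$ with non-zero differential. At each zero of rank one, the tangent to this curve is $\ker DV$. So $c$ is a critical value of $m$ on one of countably many curves.
\item If $DV(z)=0$, then $c$ is a critical value of $m$.
\end{itemize}
By Sard's theorem these values of $c$ form a null set. By Fubini's theorem the exceptional fields form a null subset of $\g$. This subset is $\sigma$-compact: it is the projection of the union over $k=0,1,2$ of the locally closed sets of pairs $(W,z)$ with
\[
V(z)=0,\qquad m(z)=0,\qquad \rank DV(z)\ge k,\qquad \rank D(V,m)(z)\le k.
\]
Together with (G1), this gives (G2).

(G3). Let $(E_i)$ be a countable family of compact balls containing a neighbourhood basis of each point. The set $\mathcal Z_i$ of the fields of $\g$ having a zero in $E_i$ is closed, so its boundary is nowhere dense. Every $W\notin\bigcup_i\partial\mathcal Z_i$ satisfies (G3).
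\end{proof}

Fix such a $W$, and a relatively compact open set $U$ such that $W\neq0$ on $\partial U$. The set
\[
K=Z(W)\cap U
\]
is compact and invariant under the flows of $\g$. By (I1), we may shrink $U$ around $K$ without changing the index.

Choose a Riemannian metric and a basis $(Y_i)$ of $\g$. By (G1), the symmetric endomorphism $\sum_i\langle Y_i,\cdot\rangle Y_i$ has rank one on $K$. Near $K$ its largest eigenvalue is therefore simple, and the eigenline is a smooth line field that coincides with $\g(p)$ for $p\in K$. Pass to a finite covering of a neighbourhood of $K$ on which both the manifold and this line field are oriented. By (I2) this does not affect the vanishing of the index, and (G1)--(G3) are preserved.

Let $e_0$ be a unit field spanning the line field, and set
\[
\alpha=\langle e_0,\cdot\rangle,\qquad f_0=\alpha(W).
\]
At $p\in K$ we have $df_0=\alpha\circ DW(p)$. This form is non-zero by (G2), and it vanishes on $e_0$. After shrinking $U$, we may therefore assume that $\nabla f_0$ and $e_0$ are independent on $U$. In particular,
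\[
S=\{f_0=0\}\cap U
\]
is an orientable surface containing $K$. Let $e_2$ be the normalised component of $\nabla f_0$ orthogonal to $e_0$, and let $e_1$ complete an oriented orthonormal frame. Then $e_1$ is tangent to $S$. We write $W=f_0e_0+f_1e_1+f_2e_2$.

The orthogonal projection of $e_0$ onto $TS$ is a nowhere vanishing field on $S$, equal to $e_0$ on $K$. Through each $p\in K$ there is an arc in $K$ tangent to $e_0$, given by the flow of any $Y\in\g$ with $Y(p)\neq0$. Hence $K$ is invariant under the projected field. From now on, orbits in $S$ are the orbits of this field.

\subsection{Analysis near a closed orbit}
Let $\gamma\subset K$ be a closed orbit. We call a side of $\gamma$ in $S$ \emph{free} if $K$ does not accumulate on $\gamma$ from that side. The \emph{winding number of a free side} is the winding number of $(f_1,f_2)$ along a nearby curve parallel to $\gamma$ on that side.

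\begin{proposition}\label{prop:closed}
Let $\gamma\subset K$ be a closed orbit.
\begin{itemize}
\item[(a)] The winding number of each free side of $\gamma$ is zero.
\item[(b)] Every orbit in $K$ that spirals to $\gamma$ lies in the interior of $K$ relative to $S$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $Y\in\g$ which is non-zero at one point of $\gamma$. Since $Z(Y)$ is invariant under the flows of $\g$, the field $Y$ has no zeros on $\gamma$. Let $\Phi_s$ be its flow and $\mu=\alpha(W)/\alpha(Y)$. Since $M$ is oriented and $d\mu\ne0$ along $\gamma$, there are tubular coordinates $(t,x,y)\in(\R/\Z)\times\R^2$ near $\gamma$ such that
\[
\gamma=\{x=y=0\},\qquad y=\mu,\qquad dt(Y)>0 .
\]
In this tube $S=\{y=0\}$. We write
\[
W=mY+u\,\partial_x+v\,\partial_y,\qquad V=(u,v).
\]
Where $V=0$ we have $m=\mu=y$. Hence
\begin{equation}\label{eq:levels}
Z(W-cY)=\{V=0,\ y=c\}\qquad\text{in the tube.}
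\end{equation}

On $S$, both $(f_1,f_2)$ and $V$ represent the class of $W$ modulo $Y$. Along $\gamma$ the change of frame is triangular, because $e_1$ and $\partial_x$ are tangent to $S$. A loop of invertible triangular matrices is null-homotopic. So, up to sign, the winding number of a free side can be computed with $V$.

Let $A(t)$ be the Jacobian matrix of $V$ with respect to $(x,y)$ at the point $(t,0,0)$. It represents the endomorphism induced by $DW$ on $TM/\R Y$. The matrices $A(t)$ are conjugate to each other through $D\Phi_s$. By (G2), at each point of $\gamma$ there is a vector $\xi$ with $DW\xi=Y$, and then $d\mu(\xi)=1$. Thus $\ker A(t)$ contains a vector of the form $(k(t),1)$, and the rank of $A$ is either identically one or identically zero.

\medskip\noindent
\textbf{The case $\rank A=1$.} The kernel is spanned by the continuous vector $(k(t),1)$, whose winding number is zero. The vector $\partial_xV(t,0,0)$ is then non-zero and spans the image of $A(t)$. Since
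\[
V(t,x,0)=x\,\partial_xV(t,0,0)+O(x^2),
\]
the orbit $\gamma$ is isolated in $K$, and (b) is empty. The winding number of either side is that of $\partial_xV(t,0,0)$. If $\tr A=0$, this vector is always parallel to $(k(t),1)$. If $\tr A\ne0$, it is never parallel to $(k(t),1)$. In both cases its winding number is zero, which proves (a).

\medskip\noindent
\textbf{The case $A=0$: the return map.} Now $V$ and all its first derivatives vanish on $\gamma$. Identify the disc $\{t=0\}$ with a neighbourhood of the origin in $\R^2$. Let $P(z)=\Phi_{T(z)}(z)$ be the return map of $Y$ to this disc. We check (H1)--(H3) for $P$ and $V(0,\cdot)$.

Condition (H1) is the invariance of $W$ modulo $Y$. By \eqref{eq:drift}, for $z$ in the disc,
\begin{equation}\label{eq:drift2}
\mu(\Phi_s(z))-\mu(z)=\Big(\int_0^s\Phi_\tau^*\beta\,d\tau\Big)\big(u(z)\partial_x+v(z)\partial_y\big).
\end{equation}
Taking $s=T(z)$ gives (H2). Differentiating \eqref{eq:drift2} at $z=0$ shows that the linearised flow along $\gamma$ preserves $dy$. In the frame $(\partial_x,\partial_y)$ of $TM/\R Y$ it is therefore given by matrices
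\[
\mathcal M(s)=\begin{pmatrix}\lambda(s)&*\\0&1\end{pmatrix},\qquad\lambda(s)>0 .
\]
Since $DP(0)=\mathcal M(T(0))$, (H3) holds as well. We use the notation of Section \ref{S:planar}, and we may assume that the side under consideration is $\{x>0\}$.

\medskip\noindent
\textbf{Proof of (b).} Possibly after replacing $Y$ by $-Y$, the orbit meets the disc at points $(\xi_j,0)$ with $\xi_j\downarrow0$ and $h_0(\xi_j)=\xi_{j+1}$. Discarding finitely many of them, we may assume that $\bar x=\xi_0$ is small. Since $h_0$ is increasing, \eqref{eq:contract} holds.

By (G3), for every small $c$ the field $W-cY$ has a zero close to the point $(0,\xi_1,0)$. We slide this zero along $Y$ into the disc. By \eqref{eq:levels} we obtain a zero $(x(c),c)$ of $V$, with $x(c)\to\xi_1$ as $c\to0$. Since $\zeta$ is upper semicontinuous and $\zeta(0)=0$, these zeros lie in $R_\eta$ for all $|c|\le\eta$, if $\eta$ is small.

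The orbit of $x(c)$ under $h_c^{\pm1}$ consists of zeros of $V(\cdot,c)$, by Lemma \ref{lem:compare}. As $h_c$ is increasing, this orbit meets $\sigma(z)$ for every $z\in R_\eta$ on the level $y=c$. Thus $V$ oscillates.

By Proposition \ref{prop:kopell}, $K$ contains the arc $\{t=0,\ y=0,\ 0<x<\bar x\}$. This is an open transverse arc in $S$ which meets the given orbit. Since $K$ is invariant, (b) follows.

\medskip\noindent
\textbf{Proof of (a).} For $z=(x,y)$ near the origin of the disc, write $\Phi_s(z)=(t(s),x(s),y(s))$. We project this trajectory onto its initial level:
\[
\pi_z(s)=(t(s),x(s),y),\qquad0\le s\le T(z).
\]
The path $\pi_z$ goes once around the tube, from $z$ to $z'$. By \eqref{eq:drift2}, $|y(s)-y|\le C|V(z)|$. Using the invariance of $W$ modulo $Y$ and the vanishing of $DV$ on $\gamma$, we obtain
\begin{equation}\label{eq:along}
V(\pi_z(s))=\mathcal M(s)V(z)+o(1)|V(z)|\qquad\text{as }z\to0,
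\end{equation}
uniformly in $s$.

The matrices $\mathcal M(s)$ preserve the two horizontal half-lines and the two open half-planes that they bound. For $\xi\neq0$, the argument of $\mathcal M(s)\xi$ thus stays at distance less than $\pi$ from that of $\xi$. By compactness the distance is at most $\pi-c_0$, with $c_0>0$ independent of $\xi$ and of $s\in[0,T(0)+1]$. Hence, if $z$ is small and $V(z)\ne0$, then $V$ does not vanish along $\pi_z$, and its argument changes along $\pi_z$ by less than $\pi$.

If $V$ has no zeros on $\sigma(z)$, let $w(z)$ be the winding number of $V$ along the loop formed by $\pi_z$ and $\sigma(z)$. This integer is locally constant in $z$. If $w(z)\ne0$, the argument of $V$ must change by more than $\pi$ along $\sigma(z)$. Therefore
\begin{equation}\label{eq:osc}
w(z)\ne0\qquad\Longrightarrow\qquad a(z)\ne0,\ \text{ and each of $u,v$ has a zero on }\sigma(z).
\end{equation}

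Suppose now that the side $\{x>0\}$ is free and has winding number $w_0\neq0$. Let $\bar x$ be small. For $z=(x,0)$ with $0<x\le\bar x$, the loop above lies in $S\setminus K$ on this side, and it goes once around the tube. Hence $w(z)=\pm w_0$. By \eqref{eq:osc}, $a(\cdot,0)$ has a constant sign on $(0,\bar x]$.

We may assume that this sign is negative. Indeed, \eqref{eq:osc} and $DV(0)=0$ give $|V(z)|=o(|a(z)|)$, so $|P(z)-z'|=|b(z)|=o(|a(z)|)$. The horizontal displacement of $P^{-1}$ equals $-a(z)$ at $P(z)$, and so it has the sign of $-a(z)$ at $z'$. If $a(\cdot,0)>0$, we therefore replace $Y$ by $-Y$, which replaces $P$ by $P^{-1}$, and we reduce $\bar x$. Thus \eqref{eq:contract} holds.

Choose $\eta$ so small that $V$ has no zeros on $\sigma(\bar x,y)$ for $|y|\le\eta$. For $z=(x,y)\in R_\eta$, the segment $\sigma(z)$ is covered by finitely many images of $\sigma(\bar x,y)$ under iterates of $h_y$. By Lemma \ref{lem:compare}, $V$ has no zeros on it. So $w$ is defined on the connected set $R_\eta$, where it is constant and non-zero.

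By \eqref{eq:osc}, $V$ oscillates. Proposition \ref{prop:kopell} then gives $V(\bar x,0)=0$. This contradicts the assumption that the side is free, and proves (a).
\end{proof}

\subsection{Computation of the index}
\begin{proposition}\label{prop:index}
$\Ind(W,U)=0$.
\end{proposition}
\begin{proof}
All topological notions in this proof are relative to $S$. By Lemma \ref{lem:surface} and Proposition \ref{prop:closed}(b), every non-closed orbit of $K$ lies in the interior of $K$. Hence $\partial K$ is a union of closed orbits.

Fix a compact neighbourhood $F_0\subset S$ of $K$. Let $\widehat K$ be the union of $K$ and of all the components of $S\setminus K$ that are contained in $F_0$. Then $\widehat K$ is compact and $\partial\widehat K\subset\partial K$. Consider a closed orbit $\gamma\subset\partial K$ and one of its sides.
\begin{itemize}
\item If the side is free, a thin open collar on that side lies in a single component of $S\setminus K$. It is therefore contained in $\widehat K$ or disjoint from it.
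\item If the side is not free, then $\widehat K$ contains a collar on that side. This is clear if $K$ contains such a collar. Otherwise, points of $\partial K$ accumulate on $\gamma$ from that side, and they lie on closed orbits. The return map of $\gamma$ is increasing, so these closed orbits correspond to its fixed points and are parallel to $\gamma$. The annulus between $\gamma$ and a close enough one lies in $F_0$, and hence in $\widehat K$.
\end{itemize}
Thus, near each orbit of its frontier, $\widehat K$ is either that orbit alone or a half-annulus bounded by it. By compactness, $\partial\widehat K$ consists of finitely many closed orbits, and every side of them not contained in $\widehat K$ is free.

We add to $\widehat K$ a thin closed collar on each of these sides. The result is a compact surface $F\subset S$ containing $K$ in its interior. By Proposition \ref{prop:closed}(a), the winding number of $(f_1,f_2)$ along each component of $\partial F$ is zero. The conclusion follows from (I3).
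\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\mathcal F$ has no common zero in $U$. Since $Z(X)\cap U$ is compact, finitely many fields of $\mathcal F$ already have no common zero on it. Let $\g$ be the span of these fields and of $X$. We replace $M$ by the open set where $\g(p)\ne\{0\}$, and $U$ by a neighbourhood of $Z(X)\cap U$ which is relatively compact in this set. Then \eqref{eq:nozero} holds, and the index of $X$ is unchanged.

By Lemma \ref{lem:generic}, there is $W\in\g$ satisfying (G1)--(G3) and so close to $X$ that no convex combination of $X$ and $W$ vanishes on $\partial U$. By (I1) and Proposition \ref{prop:index},
\[
\Ind(X,U)=\Ind(W,U)=0,
\]
which contradicts the hypothesis.
\end{proof}

\section{Some remarks on lower regularity}\label{S:remarks}
Smoothness beyond $C^1$ enters in three places: Sard's theorem in Lemma \ref{lem:generic}, Schwartz's theorem in Lemma \ref{lem:surface}, and Proposition \ref{prop:kopell}. The first two require only a few derivatives. The third uses \eqref{eq:flat} with $N=15$, so it requires a finite but much larger number, which we have not tried to optimise.

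In particular, Theorem \ref{thm:main} does not contain the $C^1$ and $C^3$ statements of \cite{BS,ABS}, and it does not decide the conjecture for $C^1$ fields. In that class a function can be non-constant on a connected set of critical points \cite{Whi}, so even the construction of the surface $S$ is unavailable.

The dimension is used through the fact that $S$ is a surface, on which compact invariant sets are governed by closed orbits. In dimension four the zero set of a generic element lies in a three-manifold, where no such description holds. We leave open the validity of \eqref{eq:question} for smooth fields in that case.

\end{document}
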